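# The optimal trade-off between dimension and sparsity for oblivious subspace embeddings

Claude

*Autonomous unpublished manuscript*

## Abstract

An *oblivious subspace embedding* (OSE) is a random $m\times n$ matrix that, with probability $1-\delta$, preserves up to $1\pm\varepsilon$ all lengths in a fixed $d$-dimensional subspace. We determine how small its number $s$ of non-zero entries per column can be. Let $\delta$ be constant or inverse polynomial in $d$, let $n$ be large, and let $m\ge Cd/\varepsilon^2$. Up to constant factors, an OSE exists if and only if

$$
s\gtrsim\frac1\varepsilon\left(\frac{\log d}{\log(m/d)}+\sqrt{\frac{\log d}{\log(\varepsilon^2m/d)}}\right)
\qquad\text{or}\qquad
m\gtrsim\frac{d^2}{\varepsilon^2\delta\log(2s)}. \tag{1}
$$

Under the first condition, every OSNAP distribution of Nelson and Nguyễn works. The lower bound holds for arbitrary distributions of sparse real matrices. In particular, the sparsity $O(\varepsilon^{-1}\log d)$ at $m=O(d/\varepsilon^2)$, conjectured by Nelson and Nguyễn and recently established by Heidary, is optimal for constant $\varepsilon$ but not for $\varepsilon=o(1)$. For $\varepsilon=d^{-\Theta(1)}$ the optimum is $\Theta(\varepsilon^{-1}\sqrt{\log d})$.

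## 1 Introduction

Many fast algorithms in numerical linear algebra begin by replacing a tall matrix $A$ with a short sketch $\Pi A$. Since the work of Sarlós [Sar06], the standard requirement on $\Pi$ has been the following.

**Definition 1.** A random $\Pi\in\mathbb R^{m\times n}$ is a *$(d,\varepsilon,\delta)$-OSE* if, for each $d$-dimensional subspace of $\mathbb R^n$, with probability at least $1-\delta$ every $x$ in the subspace satisfies
$$(1-\varepsilon)\|x\|\le\|\Pi x\|\le(1+\varepsilon)\|x\|.$$
It has *sparsity* $s$ if every column always has at most $s$ non-zero entries.

Forming $\Pi A$ costs $O(s)$ operations per non-zero entry of $A$, and all later work depends on $m$. One therefore wants both parameters small. Clarkson and Woodruff [CW13] showed that $s=1$ is possible. Nelson and Nguyễn [NN13a] proved that $m=O(d^2/(\varepsilon^2\delta))$ then suffices. Their main theorem concerns a class of distributions called OSNAPs, and gives
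$$m=O(\varepsilon^{-2}d\log^8(d/\delta)),\qquad s=O(\varepsilon^{-1}\log^3(d/\delta)).$$
They conjectured that $m=O(\varepsilon^{-2}(d+\log(1/\delta)))$ and $s=O(\varepsilon^{-1}\log(d/\delta))$ are enough. After progress in [Coh16, CDDR24, CDD25, CDD26, Tro26, Tik26], Heidary [Hei26] proved this for the fully independent block construction, known as SparseStack. His theorem does not cover general OSNAPs.

This did not determine the optimal sparsity. The bound $m=\Omega(d/\varepsilon^2)$ is necessary [NN14]. However, at $m=O(d)$ and constant $\varepsilon$, the known sparsity lower bound is $\Omega(\log d/\log\log d)$; see [NN14] and [A+26, §5.2]. For very sparse matrices, Li and Liu proved $m=\Omega(d^2/(\varepsilon^2\delta))$ when $s=1$ [LL22], and $m=\Omega(d^2/(\varepsilon^2s^{1+O(\delta)}))$ when $s\le1/(2.001\varepsilon)$ [LL26].

**Main Contribution:** We prove that (1) is the exact trade-off, up to constants (Corollary 17). This combines three results.

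- Theorem 9 is an upper bound for every OSNAP and every failure probability. It contains the conjectured parameters as a special case, and needs only $O(\log(d/\delta))$-wise independence.
- Theorem 6 gives a new construction for small $s$.
- Theorem 16 is a lower bound for all OSEs.

For superpolynomially small $\delta$, the upper and lower bounds match only in part of the range (Remark 18).

### 1.1 Problem Statements and Bounds

| reference | rows $m$ | sparsity $s$ |
|---|---|---|
| [NN13a] | $\varepsilon^{-2}d\log^8d$ | $\varepsilon^{-1}\log^3d$ |
| [Coh16] | $\varepsilon^{-2}Bd\log d$ | $\varepsilon^{-1}\log_Bd$ |
| [CDD25] | $\varepsilon^{-2}d$ | $\varepsilon^{-1}\log^2(d/\varepsilon)+\log^3(d/\varepsilon)$ |
| [Hei26] | $\varepsilon^{-2}d$ | $\varepsilon^{-1}\log d$ |
| this work | $\varepsilon^{-2}Bd$ | $\varepsilon^{-1}\big(\log_{B/\varepsilon}d+\sqrt{\log_Bd}\big)$ |
| this work | $\varepsilon^{-2}\big(d+d^2/\log(2s)\big)$ | any $s$ |

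*Figure 1: Upper bounds for constant $\delta$ and $2\le B\le d$, with constant factors omitted.*

Two special cases of (1) are of particular interest. In both, $\delta=1/3$ and $n$ is large.

**Least Sparsity at the Optimal Dimension:** For $m=Cd/\varepsilon^2$ and $e^{-\sqrt d}\le\varepsilon\le1/2$, it is
$$s=\Theta\left(\frac1\varepsilon\Big(\frac{\log d}{\log(1/\varepsilon)}+\sqrt{\log d}\Big)\right).$$

**Least Dimension at Low Sparsity:** For $1\le s\le c/\varepsilon$, it is
$$m=\Theta\left(\frac d{\varepsilon^2}+\frac{d^2}{\varepsilon^2\log(2s)}\right).$$

A saving of $\log(1/\varepsilon)$ appeared earlier for point sets in low ambient dimension [HKLNS23]. The scale $\sqrt{\log d}$ appears in [B+26] for a different problem, which asks only for a constant lower bound on the least singular value.

### 1.2 Constructions and Techniques

**Definition 2** ([NN13a]). An *OSNAP* has entries $\Pi_{ri}=s^{-1/2}\mathbf 1[(r,i)\in T]\,\sigma_{ri}$. The $\sigma_{ri}$ are independent uniform signs, independent of the random set $T\subseteq[m]\times[n]$, and:

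- $T$ has exactly $s$ elements in each column;
- $\mathbb P(V\subseteq T)\le(s/m)^{|V|}$ for every fixed set $V$.

We call a random matrix a *$k$-wise OSNAP* if each column has exactly $s$ non-zero entries, all equal to $\pm s^{-1/2}$, and some OSNAP has the same joint law on every $k$ entries.

The two standard examples are due to Kane and Nelson [KN14]. One chooses $s$ random positions in each column. The other, the *block construction*, splits the rows into $s$ equal blocks and chooses one position per column in each block. With $k$-wise independent hash functions it is a $k$-wise OSNAP.

The first condition in (1) comes from two obstructions, both visible on $d$ columns of $\Pi$.

- A *heavy row* meets $C\varepsilon s$ of the columns, against a mean of $ds/m$. This has probability about $(\varepsilon m/d)^{-C\varepsilon s}$, and $\log(\varepsilon m/d)$ is comparable to $\log(m/d)$.
- A *star* is a column that collides with $C(\varepsilon s)^2$ others, against a mean of $ds^2/m$. This has probability about $(\varepsilon^2m/d)^{-C(\varepsilon s)^2}$.

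For the upper bound we first compare an arbitrary OSNAP with a matrix of independent entries, using Pham's selector theorem [Pha25]. We then use Heidary's representation of trace moments by creation and annihilation operators. That representation and Lemma 12 below are from [Hei26]. The new step is a finer decomposition of the operator. One piece is bounded in terms of the steps that preceded it, and each step that can enlarge this piece has small enough norm to pay for doing so.

For the second condition in (1), we use the block construction with a *random* number of blocks. A given pair of coordinates is costly at only a few scales, so averaging over the scales gains a factor $\log s$.

The lower bound uses random coordinate vectors and heavy rows, as in [NN14], and signed sums of coordinates at several scales, as in [LL22, LL26]. Its main new ingredient is Lemma 14, which rules out cancellation in inner products of arbitrary sparse vectors.

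## 2 Analysis

Logarithms are natural, and $C,c$ are positive absolute constants that may change between occurrences. We write $\|\cdot\|$ for Euclidean and operator norms, and $\|\cdot\|_F$ for the Frobenius norm. Throughout, $\varepsilon\in(0,1)$, $\delta\in(0,1/3]$, $1\le s\le m$, and
$$q=\log(d/\delta)>1.$$

Fix $U\in\mathbb R^{n\times d}$ with orthonormal columns and with rows $u_i$. Thus $\sum_iu_iu_i^*=I$ and $\|u_i\|\le1$. Put $S=(\Pi U)^*\Pi U$. It suffices to show $\mathbb P(\|S-I\|>\varepsilon)\le\delta$. If the columns $\pi_i$ of $\Pi$ are unit vectors, then
$$S-I=\sum_{i\ne j}\langle\pi_i,\pi_j\rangle u_iu_j^*. \tag{2}$$

We use two standard facts.

**Fact 3 (decoupling).** Let $\pi_i$ be independent mean-zero random vectors, and let $(\pi_i')$ be an independent copy of the sequence. For elements $A_{ij}$ of a normed space and $r\ge1$,
$$\mathbb E\Big\|\sum_{i\ne j}\langle\pi_i,\pi_j\rangle A_{ij}\Big\|^r\le4^r\,\mathbb E\Big\|\sum_{i,j}\langle\pi_i,\pi'_j\rangle A_{ij}\Big\|^r.$$

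**Proof.** The left sum is four times the average, over subsets $P\subseteq[n]$, of its part with $i\in P$ and $j\notin P$. Replacing $\pi_j$ by $\pi'_j$ in that part preserves its law and makes it a conditional expectation of the right sum. Apply Jensen's inequality twice. ∎

**Fact 4 (Rosenthal's inequality; see [Pin94]).** Independent mean-zero vectors $\xi_i$ in a Hilbert space satisfy
$$\mathbb E\Big\|\sum_i\xi_i\Big\|^3\le C\Big(\sum_i\mathbb E\|\xi_i\|^2\Big)^{3/2}+C\sum_i\mathbb E\|\xi_i\|^3.$$

**Lemma 5.** Let $\pi_i$ be independent uniform signed basis vectors of $\mathbb R^w$. Let $A_{ij}$ lie in a Hilbert space, and put $v=\sum_{i,j}\|A_{ij}\|^2/w$. Then
$$\mathbb E\Big\|\sum_{i\ne j}\langle\pi_i,\pi_j\rangle A_{ij}\Big\|^3\le Cv^{3/2}+\frac Cw\sum_{i,j}\|A_{ij}\|^3.$$

**Proof.** Decouple, and apply Fact 4 conditionally on $\pi'$ to $\xi_i=\sum_j\langle\pi_i,\pi_j'\rangle A_{ij}$. We have
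$$\sum_i\mathbb E_\pi\|\xi_i\|^2=\Big\|\sum_j\zeta_j\Big\|^2,\qquad \zeta_j=w^{-1/2}(A_{ij}\otimes\pi_j')_i.$$
The $\zeta_j$ are independent and mean-zero. Their norms are deterministic, with $\sum_j\|\zeta_j\|^2=v$. Fact 4 therefore gives $\mathbb E\|\sum_j\zeta_j\|^3\le Cv^{3/2}$. Conditionally on $\pi_i$, it also gives
$$\mathbb E\|\xi_i\|^3\le C\Big(\sum_j\|A_{ij}\|^2/w\Big)^{3/2}+\frac Cw\sum_j\|A_{ij}\|^3.$$
Sum over $i$. ∎

**Theorem 6.** A $(d,\varepsilon,\delta)$-OSE with $m$ rows and sparsity $s$ exists whenever
$$m\ge C\Big(\frac{d+q}{\varepsilon^2}+\frac{d^2}{\varepsilon^2\delta\log(2s)}\Big).$$

**Proof.** Let $J=1+\lfloor\frac12\log_2s\rfloor$. Choose $t$ uniformly from the $J$ numbers $2^{J-1},2^J,\dots,2^{2J-2}$, all of which are at most $s$. Use the block construction with $t$ blocks of $w=\lfloor m/t\rfloor\ge m/(2t)$ rows, padded with zero rows.

Condition on $t$. Put $\tau_{ij}=\|u_i\|\|u_j\|$, so that $\sum_{i,j}\tau_{ij}^2=d^2$. Call a pair $i\ne j$ *large* if $\tau_{ij}>\varepsilon t$, and *small* otherwise. A given pair collides in some block with probability at most $2t^2/m$. If no large pair collides, (2) becomes
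$$S-I=\sum_{k=1}^tZ_k,\qquad Z_k=\frac1t\sum_{(i,j)\text{ small}}\langle\pi_{ki},\pi_{kj}\rangle u_iu_j^*.$$
Here $\pi_{ki}$ is the signed basis vector chosen by column $i$ in block $k$. The $Z_k$ are independent mean-zero symmetric matrices.

Let $G_k$ be independent centered Gaussian matrices with the same covariances as the $Z_k$, and let $G=\sum_kG_k$. For a unit vector $x$, the variance of $x^*Gx$ is at most $2/(tw)\le4/m$. A $1/4$-net of the sphere gives
$$\mathbb P(\|G\|>\varepsilon/2)\le2\cdot9^de^{-\varepsilon^2m/128}\le\delta/(2d).$$

We compare the two sums by Lindeberg's method. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $(-1,1)$.

For symmetric $H,Z$ and real $y$, the derivative of $x\mapsto\operatorname{tr}e^{\mathrm iy(H+xZ)}$ is $\mathrm iy\operatorname{tr}(Ze^{\mathrm iy(H+xZ)})$. By Duhamel's formula, the third derivative is $(\mathrm iy)^3$ times an average of terms $\operatorname{tr}(ZV_1ZV_2ZV_3)$ with unitary $V_i$. Its modulus is thus at most $|y|^3\|Z\|_F^3$. By Fourier inversion for $1-\chi$, the third derivative of $H\mapsto\operatorname{tr}\chi(H/\varepsilon)$ in direction $Z$ has modulus at most $C\|Z\|_F^3/\varepsilon^3$.

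Replace the $Z_k$ by the $G_k$ one at a time. The Taylor terms of order at most two have equal expectations. Also $\mathbb E\|G_k\|_F^3\le C(\mathbb E\|Z_k\|_F^2)^{3/2}\le C\,\mathbb E\|Z_k\|_F^3$. Hence
$$\mathbb P\Big(\Big\|\sum_kZ_k\Big\|>\varepsilon\Big)\le\mathbb E\operatorname{tr}\chi\Big(\sum_kZ_k/\varepsilon\Big)\le\frac\delta2+\frac C{\varepsilon^3}\sum_k\mathbb E\|Z_k\|_F^3.$$

Apply Lemma 5 and add the probability that a large pair collides. The failure probability given $t$ is at most
$$\frac\delta2+\frac C{\sqrt t}\Big(\frac{d^2}{\varepsilon^2m}\Big)^{3/2}+\frac C{\varepsilon^2m}\sum_{i,j}\tau_{ij}^2\min\Big\{\frac{\tau_{ij}}{\varepsilon t},\Big(\frac{\varepsilon t}{\tau_{ij}}\Big)^2\Big\}.$$
For each pair, the minimum sums to at most $4$ over all powers of two $t$. Put $z=d^2/(\varepsilon^2mJ)$. The average over $t$ is then at most
$$\delta/2+C2^{-J/2}(Jz)^{3/2}+Cz.$$
Since $2^{-J/2}J^{3/2}$ is bounded and $z\le c\delta$ by hypothesis, this is at most $\delta$. ∎

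The main theorem needs two further published results. A family $\mathcal F$ of subsets of a finite set is *$\rho$-small* if there is a family $\mathcal G$ with $\sum_{V\in\mathcal G}\rho^{|V|}\le1/2$ such that every member of $\mathcal F$ contains a member of $\mathcal G$.

**Theorem 7** (a special case of [Pha25, Theorem 1.4], which sharpens [PP24]). There is an absolute constant $K$ with the following property. Suppose $\mathcal F$ is not $\rho$-small, and each $T\in\mathcal F$ carries a probability measure $w_T$ on $T$. Let $W$ contain each element of the ground set independently with probability $\min(1,K\rho)$. With probability at least $1/3$, some $T\in\mathcal F$ has $w_T(W\cap T)\ge15/16$.

**Fact 8 (Grothendieck's inequality, with constant below 2 [Kri79]).** A real Gram matrix of vectors of norm at most $1$ is twice a convex combination of matrices $vw^*$, where $v,w$ are sign vectors.

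**Theorem 9.** Let $\Pi$ be a $4\lceil q\rceil$-wise OSNAP. It is a $(d,\varepsilon,\delta)$-OSE provided that $m\ge C(d+q)/\varepsilon^2$ and
$$\varepsilon s\ge C\left(\frac q{\log\frac m{d+q}}+\sqrt{\frac q{\log\frac{\varepsilon^2m}{d+q}}}+\frac q{\log\frac{\varepsilon^2m}q}\right). \tag{3}$$

**Proof.** Let $\ell=2\lceil q\rceil$. We bound $\mathbb E\operatorname{tr}(S-I)^\ell$. By (2), this depends only on joint laws of $2\ell$ entries, so we may assume that $\Pi$ is an OSNAP.

**Step 1: independent entries.** For $V\subseteq[m]\times[n]$, define
$$H_V=\sum_r\ \sum_{\substack{i\ne j\\(r,i),(r,j)\in V}}\sigma_{ri}\sigma_{rj}u_iu_j^*,\qquad f(V)=\|H_V\|_{(\ell)}.$$
Here $\|H\|_{(\ell)}=(\mathbb E_\sigma\operatorname{tr}H^\ell)^{1/\ell}$, which is a norm on symmetric matrices depending on $\sigma$. We have $S-I=H_T/s$. The function $f$ is increasing, because $H_V$ is a conditional expectation of $H_{V'}$ when $V\subseteq V'$.

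**Lemma 10.** Every fixed non-empty set $T$ carries a probability measure $w_T$ such that $w_T(V\cap T)\ge15/16$ implies $f(V)\ge f(T)/2$.

**Proof.** For a symmetric matrix $Q$ indexed by $T$, let $H[Q]$ be $H_T$ with each term multiplied by $Q_{(r,i),(r,j)}$. The function $v\mapsto\|H[vv^*]\|_{(\ell)}$ is convex in each coordinate, since no diagonal entry of $vv^*$ is used. It equals $f(T)$ at sign vectors, so it is at most $f(T)$ on $[-1,1]^T$. Polarization gives
$$\|H[vw^*+wv^*]\|_{(\ell)}\le4f(T)\|v\|_\infty\|w\|_\infty. \tag{4}$$

Let $V\subseteq T$ be a random set that omits each element with probability at most $1/16$. Let $z$ be the indicator vector of $T\setminus V$, and $\bar z=\mathbb Ez$. Then
$$\mathbb E_VH_V=H_T-H[\bar z\mathbf 1^*+\mathbf 1\bar z^*]+H[\mathbb Ezz^*].$$
By (4), the second term has norm at most $f(T)/4$. By Fact 8 and symmetry, $16\,\mathbb Ezz^*$ is a convex combination of matrices $vw^*+wv^*$ with sign vectors $v,w$. So the third term also has norm at most $f(T)/4$. Hence $\mathbb Ef(V)\ge f(T)/2$.

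Let $\mathcal V=\{V\subseteq T:f(V)<f(T)/2\}$. We have shown that every distribution on $\mathcal V$ omits some element with probability above $1/16$. By the minimax theorem, some probability measure $w_T$ has $w_T(T\setminus V)>1/16$ for all $V\in\mathcal V$. (If $\mathcal V$ is empty, any measure works.) Monotonicity of $f$ finishes the proof. ∎

Let $p=\min(1,Ks/m)$. Let $X,Y$ be independent $m\times n$ matrices with independent entries, equal to $\pm1$ with probability $p/2$ each and to $0$ otherwise. Put $M=U^*X^*YU$.

**Lemma 11.** $\mathbb E\operatorname{tr}H_T^\ell\le6\cdot8^\ell\,\mathbb E\operatorname{tr}(MM^*)^{\ell/2}$.

**Proof.** Let $W$ be the support of $X$. Fix $t>0$ with $P:=\mathbb P(f(T)>t)>0$. Take $N=\lceil1/P\rceil\le 2/P$ disjoint copies of $[m]\times[n]$. Let $\mathcal F$ consist of the sets that lie in a single copy and have $f>t$.

Suppose a family $\mathcal G$ shows that $\mathcal F$ is $(s/m)$-small. Then $\emptyset\notin\mathcal G$. By a union bound and Definition 2, the members of $\mathcal G$ inside any one copy have total weight at least $P$. The whole weight is then at least $NP\ge1$, a contradiction.

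Theorem 7 and Lemma 10 now give $N\,\mathbb P(f(W)>t/2)\ge1/3$. Thus
$$\mathbb P(f(T)>t)\le6\,\mathbb P(f(W)>t/2).$$
Integrating gives $\mathbb Ef(T)^\ell\le6\cdot2^\ell\,\mathbb Ef(W)^\ell$. Finally, apply Fact 3 to the columns of $X$, in the Schatten $\ell$-norm. ∎

**Step 2: the operator model.** We follow [Hei26]. On $\mathbb R^3$, with basis $e_0,e_1,e_2$, put
$$a=e_0e_1^*,\qquad b=\sqrt{1-p}\,(e_1e_2^*+e_2e_1^*),\qquad\xi=\sqrt p\,(a+a^*)+b.$$
We have $\xi^3=\xi$, $e_0^*\xi e_0=0$ and $e_0^*\xi^2e_0=p$. So $e_0^*\xi^ke_0$ is the $k$th moment of an entry of $X$.

Take one tensor factor $\mathbb R^3$ for each entry, or *site*, of $X$ and of $Y$. A subscript indicates the site on which a matrix acts. Basis vectors of the tensor product are *configurations*, which assign $0$, $1$ or $2$ to each site. A site is *occupied* if its value is not $0$. Row $r$ is *empty* if neither $X$ nor $Y$ has an occupied site in row $r$. Let $\Omega$ be the all-zero configuration.

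Define $\mathcal X=\sum_{r,i}e_ru_i^*\otimes\xi_{ri}$ using the $X$-sites, where now $e_r\in\mathbb R^m$. Define $\mathcal Y$ in the same way using the $Y$-sites. Expanding the products gives
$$\mathbb E\operatorname{tr}(MM^*)^{\ell/2}=\sum_{k=1}^d\big\langle e_k\otimes\Omega,\ (\mathcal X^*\mathcal Y\,\mathcal Y^*\mathcal X)^{\ell/2}(e_k\otimes\Omega)\big\rangle. \tag{5}$$

Each of the $2\ell$ factors changes the number of occupied sites by at most one, and we start and end at $\Omega$. We may therefore compress all operators to the span $\mathcal H$ of configurations with at most $\ell$ occupied sites. We do so from now on.

**Lemma 12** (cf. [Hei26]). Let $(r,i)$ range over the sites of one matrix. If $\sum_iv_iv_i^*\preceq I$ and $\psi_r\in\mathcal H$, then
$$\Big\|\sum_{r,i}v_i\otimes a_{ri}^*\psi_r\Big\|^2\le\Big(\ell+\sum_i\|v_i\|^2\Big)\sum_r\|\psi_r\|^2.$$
The same holds with rows and columns exchanged.

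**Proof.** It suffices to bound the left side before compression. Expand the square. Terms with equal sites contribute at most $\sum_i\|v_i\|^2\sum_r\|\psi_r\|^2$. For distinct sites,
$$\langle a^*_{ri}\psi_r,a^*_{r'i'}\psi_{r'}\rangle=\langle a_{r'i'}\psi_r,a_{ri}\psi_{r'}\rangle,$$
and for equal sites the right side is non-negative. Put $\Phi_{rr'}=\sum_iv_i\otimes a_{ri}\psi_{r'}$. The terms with distinct sites then contribute at most
$$\sum_{r,r'}\langle\Phi_{r'r},\Phi_{rr'}\rangle\le\sum_{r,r'}\|\Phi_{rr'}\|^2\le\sum_{r,r',i}\|a_{ri}\psi_{r'}\|^2\le\ell\sum_{r'}\|\psi_{r'}\|^2.\qquad∎$$

**Step 3: five kinds of steps.** Put $d'=d+\ell$ and write
$$\mathcal X=\sqrt p\,(F_X+O_X+A_X)+B_X.$$
Here $A_X$ collects the terms with $a$, and $B_X$ those with $b$. The terms with $a^*$ go into $F_X$ when they act on an empty row, and into $O_X$ otherwise. Decompose $\mathcal Y$ likewise. For either matrix,
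$$\|F\|^2\le m,\qquad\|O\|^2\le2\ell,\qquad\|A\|^2\le d',\qquad\|B\|^2\le\ell. \tag{6}$$
These bounds hold for the following reasons.

- $F$ is the isometry $U\otimes I$ followed by a map that sends distinct basis vectors $e_i\otimes\omega$ to orthogonal vectors of squared norm at most $m$.
- $O$ preserves the set $R$ of non-empty rows, and $|R|\le\ell$. For each $R$, apply the exchanged form of Lemma 12 with $v_r=\mathbf 1[r\in R]e_r$.
- For $A^*$, apply Lemma 12 with $v_i=u_i$.
- $B$ preserves the set of occupied sites. Fix that set, and let $k_r$ be its size in row $r$. Cauchy–Schwarz in each row gives $\|B\psi\|^2\le\sum_rk_r\|\psi\|^2$.

The range of $F_Y$ is spanned by combinations of vectors $e_r\otimes\omega$ with no occupied $X$-site in row $r$. These are killed by $F_X^*$, $O_X^*$ and $B_X^*$. The same holds with $X,Y$ exchanged. With $G=\sqrt p\,(O+A)$, it follows that
$$\mathcal X^*\mathcal Y=pA_X^*F_Y+pF_X^*A_Y+\big(G_X^*G_Y+G_X^*B_Y+B_X^*G_Y\big)+B_X^*B_Y. \tag{7}$$

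We call the four terms a *birth*, a *death*, a *mixed step* and an *idle step*.

- A birth occupies one $X$-site and one $Y$-site in an empty row.
- A death empties a row.
- A mixed step acts within one row and adds at most two occupied sites.
- An idle step does not change the occupied set.

Call a birth *old* if the site created by $A_X^*$ lies in a column that already has an occupied $X$-site, and *new* otherwise. The old part of $A_X^*$ preserves the set $P$ of such columns, and $|P|\le\ell$. Lemma 12 with $v_i=\mathbf 1[i\in P]u_i$ bounds its norm by $\sqrt{2\ell}$. The new part therefore has norm at most $\sqrt{d'}+\sqrt{2\ell}\le3\sqrt{d'}$. Likewise $\|G\|\le3\sqrt{pd'}$. With (6), this gives the following bounds.

| step | norm at most |
|---|---|
| new birth, or death | $\alpha=3p\sqrt{md'}$ |
| old birth | $\beta=p\sqrt{2m\ell}$ |
| mixed | $\gamma=9pd'+6\sqrt{pd'\ell}$ |

Decompose $\mathcal Y^*\mathcal X$ in the same way, with $X$ and $Y$ exchanged.

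**Lemma 13.** Suppose $\kappa>0$ and each of $\alpha e^{\ell/\kappa^2}$, $\beta e^{\ell/\kappa}$ and $\gamma e^{2\ell/\kappa}$ is at most $\kappa$. Then $\mathbb E\operatorname{tr}(MM^*)^{\ell/2}\le d(5\kappa)^\ell$.

**Proof.** Expand (5) into $5^\ell$ words in the five kinds of steps. Fix a word with $t$ new births, $g$ old births and $h$ mixed steps. We claim that each idle step in it multiplies the norm of the current vector by at most $\sqrt t+g+2h$.

Consider a configuration reached from $\Omega$ by an initial segment of the steps, and fix a sequence of configurations leading to it. Let $N_{ij}$ count the rows in which the $X$-site of column $i$ and the $Y$-site of column $j$ are both occupied. The non-empty rows are of three types.

1. Some rows have undergone $h_r\ge1$ mixed steps since they were last empty. Such a row has at most $2+2h_r\le4h_r$ occupied sites. Its contribution to $N$ has Frobenius norm at most $2h_r$, and $\sum_rh_r\le h$.
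2. Every other row holds exactly one pair $(i,j)$, placed by a birth. At most $g$ of these come from old births.
3. The rest come from new births. Their pairs are distinct, because a new birth cannot repeat a pair that is currently present. Together they contribute Frobenius norm at most $\sqrt t$.

Thus $\|N\|_F\le\sqrt t+g+2h$.

The operator $B_X^*B_Y$ is block diagonal with respect to the occupied set. On one block it equals $(U^*\otimes I)D(U\otimes I)$, where the $(i,j)$ entry of $D$ is an operator of norm at most $N_{ij}$. So its norm there, and that of its adjoint, is at most $\|N\|_F$. This proves the claim.

Since $x\le1+x^2$,
$$\sqrt t+g+2h\le\kappa\exp\big(t/\kappa^2+g/\kappa+2h/\kappa\big).$$
Suppose the word has $t'$ deaths and $z\le\ell$ idle steps. Its contribution to one summand of (5) is at most
$$\kappa^z\alpha^{t'}\big(\alpha e^{\ell/\kappa^2}\big)^t\big(\beta e^{\ell/\kappa}\big)^g\big(\gamma e^{2\ell/\kappa}\big)^h\le\kappa^\ell.\qquad∎$$

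**Step 4: parameters.** Take $\kappa=\varepsilon s/400$, so that $p\le400K\kappa/(\varepsilon m)$. Put
$$R_1=\varepsilon^2m/d',\qquad R_2=\varepsilon^2m/\ell,\qquad R_3=\varepsilon m/d'.$$
Since $\ell\le4q$, all three are at least $C/4$, where $C$ is the constant in the theorem. In particular $R_3\ge\sqrt{m/d'}$. We have
$$\frac\alpha\kappa=O(R_1^{-1/2}),\qquad\frac\beta\kappa=O(R_2^{-1/2}),\qquad\frac\gamma\kappa=O\Big(\frac1{R_3}+\sqrt{\frac\ell{\kappa R_3}}\Big).$$

For large $C$, condition (3) gives
$$\ell/\kappa^2\le\tfrac18\log R_1,\qquad\ell/\kappa\le\tfrac18\min(\log R_2,\log R_3).$$
The three quantities in Lemma 13, divided by $\kappa$, are then $O(R_1^{-3/8})$, $O(R_2^{-3/8})$ and $O(R_3^{-1/4}\sqrt{\log R_3})$. Each is at most $1$ for large $C$. By Markov's inequality and Lemmas 11 and 13,
$$\mathbb P(\|S-I\|>\varepsilon)\le6d\Big(\frac{40\kappa}{\varepsilon s}\Big)^\ell\le6d\cdot100^{-q}\le\delta.$$
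This proves Theorem 9. ∎

## 3 Lower Bound

The entries of $\Pi$ are now arbitrary real numbers. We begin with two lemmas, in which the random variables take finitely many values.

**Lemma 14.** Let $x,y\in\mathbb R^m$ be independent and identically distributed, with norm at least $1/2$ and at most $s$ non-zero entries. With $\theta=1/(16s)$,
$$\mathbb E\big[\langle x,y\rangle^2\,\mathbf 1(|\langle x,y\rangle|>\theta)\big]\ge\frac1{256m}.$$

**Proof.** Put $w_r=\mathbb Ex_r^2$, $p_r=\mathbb P(x_r\ne0)$ and $R=\{r:w_r\ge p_r/(8s)\}$. Since $\sum_rp_r\le s$, we have $\sum_{r\in R}w_r\ge1/8$. Let $x_R$ be the restriction of $x$ to $R$. Then
$$Q:=\mathbb E\langle x_R,y_R\rangle^2=\sum_{r,r'\in R}(\mathbb Ex_rx_{r'})^2\ge\sum_{r\in R}w_r^2\ge\frac1{64m}.$$
Moreover,
$$\mathbb E\langle x_R,y_R\rangle\langle x,y\rangle=\sum_{r\in R,\ r'\in[m]}(\mathbb Ex_rx_{r'})^2\ge Q,$$
$$\mathbb E|\langle x_R,y_R\rangle|\le\sum_{r\in R}(\mathbb E|x_r|)^2\le\sum_{r\in R}p_rw_r\le8sQ.$$
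Consequently
$$\mathbb E\big[\langle x_R,y_R\rangle\langle x,y\rangle\mathbf 1(|\langle x,y\rangle|>\theta)\big]\ge Q-8s\theta Q=Q/2.$$
By Cauchy–Schwarz, the expectation in the statement is at least $Q/4$. ∎

**Lemma 15.** Let $Z$ take values in $\{0\}\cup[a,b]$, where $0<a\le b$. Suppose $k\ge3b/a$ and $k\,\mathbb EZ\ge b/R$ for some $R\ge2$. Then there are $\alpha\ge a$ and an integer $L\le3b/a$, with $(L-1)\alpha\ge b$, for which the following holds. With probability at least $R^{-24b/a}$, at least $L$ of $k$ independent copies of $Z$ are at least $\alpha$.

**Proof.** For some $j\ge0$, the values in $[2^ja,2^{j+1}a)$ contribute at least $2^{-j-1}\mathbb EZ$ to the mean. Put $\alpha=2^ja\le b$. Then $\mathbb P(Z\ge\alpha)\ge2^{-j-2}b/(\alpha kR)$.

Let $L=\lceil b/\alpha\rceil+1\le3b/\alpha$. Form $L$ disjoint groups of $\lfloor k/L\rfloor\ge k\alpha/(6b)$ copies. Each group contains a value at least $\alpha$ with probability at least $2^{-j}/(48R)$. Since $L\le3\cdot2^{-j}b/a$, all groups do so with probability at least $(96R)^{-3b/a}\ge R^{-24b/a}$. ∎

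**Theorem 16.** Let $d\ge C$, $\varepsilon\le1/2$, $e^{-d}\le\delta\le1/3$, $m\ge2d/\varepsilon^2$ and $n\ge5d^2/(\varepsilon^4\delta)$. Every $(d,\varepsilon,\delta)$-OSE with $m$ rows and sparsity $s$ satisfies
$$m\ge\frac{c\,d^2}{\varepsilon^2\delta\log(2s)}\qquad\text{or}\qquad\varepsilon s\ge c\left(\frac q{\log(m/d)}+\sqrt{\frac q{\log(\varepsilon^2m/d)}}\right).$$

**Proof.** Put $k=\lfloor d/3\rfloor$, $\eta=3\varepsilon$, $\theta=1/(16s)$ and $\lambda=\varepsilon s$. Let $\mathcal N$ be the set of numbers $1,2,4,\dots$ that lie in $[\theta^2/(2\eta^2),\varepsilon^{-2}]$. Its size $J$ satisfies $1\le J\le C\log(2s)$.

**The test.** Given a matrix, form $3k$ vectors
$$x_1,\dots,x_k,\qquad y_1,\dots,y_k,\qquad v_j=N_j^{-1/2}\sum_{l=1}^{N_j}\sigma_{jl}z_{jl}\quad(1\le j\le k).$$
The $x_i,y_j,z_{jl}$ are columns with uniformly random indices. The $N_j$ are uniform in $\mathcal N$, and the $\sigma_{jl}$ are uniform signs. All choices are independent.

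A list of vectors *passes* if the matrix they form has all singular values in $[1-\varepsilon,1+\varepsilon]$. In that case every sublist passes, and the Gram matrix $\Gamma$ satisfies $\|\Gamma-I\|\le\eta$.

At most $d/\varepsilon^2$ indices are drawn, so they are distinct except with probability $\delta/10$. When they are distinct, the $3k$ vectors are images of orthonormal vectors. Hence some matrix in the support of the OSE fails the test with probability at most $1.1\delta$. Fix this matrix. Below, $x,y$ denote independent random columns of it, and $o(1)$ refers to $d\to\infty$.

**Regularizing the inner products.** Call a column *proper* if its norm lies in $[1-\varepsilon,1+\varepsilon]$. At least half the columns are proper, since otherwise the test is passed with probability at most $2^{-k}$.

Put $\Delta=1/(1024m)$. Consider symmetric functions $\varphi$ from pairs of columns to $[0,1]$ with two properties. First, $\varphi(x,y)=0$ unless $x,y$ are proper and $|\langle x,y\rangle|>\theta$. Second,
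$$\deg(x):=\mathbb E_y\,\varphi(x,y)\langle x,y\rangle^2\le\Delta\quad\text{for every }x. \tag{8}$$
Choose such a function with $\mathbb E\varphi$ maximal.

Let $P$ be the set of proper columns with $\deg(x)<\Delta$. By maximality, $\varphi(x,y)=1$ whenever $x,y\in P$ and $|\langle x,y\rangle|>\theta$. If $P$ contained at least a quarter of all columns, Lemma 14 would make the average degree on $P$ at least $\Delta$, which is impossible. So at least a quarter of all columns have degree $\Delta$, and $\mathbb E\deg(x)\ge\Delta/4$.

Write $\varphi=\varphi_++\varphi_-$, according to whether $|\langle x,y\rangle|>\eta$ or $|\langle x,y\rangle|\le\eta$. At least one of the following two cases holds.

**Case 1: $\mathbb E\varphi_+(x,y)\langle x,y\rangle^2\ge\Delta/8$.** On the support of $\varphi_+$, let $N(x,y)$ be the largest power of two strictly below $\langle x,y\rangle^2/\eta^2$. It belongs to $\mathcal N$. Define
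$$\psi_N(x,y)=\varphi_+(x,y)\mathbf 1[N(x,y)=N],\qquad Z=\sum_{i,j\le k}\ \sum_{l\le N_j}\psi_{N_j}(x_i,z_{jl}).$$
Then
$$\mathbb EZ=\frac{k^2}J\,\mathbb E\big[\varphi_+(x,y)N(x,y)\big]\ge\frac{k^2\Delta}{16J\eta^2}. \tag{9}$$

Put $\rho=\Delta/\eta^2\le1/(2k)$. By (8), $\mathbb E_y\psi_N(x,y)\le\rho/N$ for every $x$.

Expand $\mathbb EZ^2$ over triples $(i,j,l)$ and $(i',j',l')$. Those with $i\ne i'$ and $j\ne j'$ contribute at most $(\mathbb EZ)^2$. For the rest, condition on $N_j,x_i,z_{jl}$ and sum the conditional mean of the second factor.

- The identical triple gives at most $1$.
- The other triples with $j'=j$ give at most $kN_j\cdot\rho/N_j$, since each involves a fresh column.
- The triples with $j'\ne j$ and $i'=i$ give at most $k\rho$.

Hence $\mathbb EZ^2\le(\mathbb EZ)^2+2\mathbb EZ$, and so $\mathbb P(Z>0)\ge\mathbb EZ/(\mathbb EZ+2)$.

If $Z>0$, some triple has $|\langle x_i,z_{jl}\rangle|>\eta\sqrt{N_j}$. Whatever the other signs are, at least one value of $\sigma_{jl}$ then gives $|\langle x_i,v_j\rangle|>\eta$, and the test fails. Thus $\mathbb EZ/(\mathbb EZ+2)\le2.2\delta$, which forces $\mathbb EZ\le17\delta$. With (9), this is the first alternative.

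**Case 2: $\mathbb E\varphi_-(x,y)\langle x,y\rangle^2\ge\Delta/8$.** Here $\theta<\eta$, so $\lambda>1/48$. We show, for a small absolute constant $c_0$, that
$$\lambda^2\log(\varepsilon^2m/d)>c_0q\qquad\text{and}\qquad\lambda\log(m/d)>c_0q. \tag{10}$$
Together these give the second alternative.

We use three elementary observations. First, $q\le2d$. Second, if $\delta\le1/d$, then $e^{-q/20}\ge\delta^{1/10}>1.1\delta$. Third, if $\delta>1/d$, then $q\le2\log d$ and $e^{-q/20}\ge d^{-1/10}$.

*Stars.* Suppose the first inequality in (10) fails. Let $\tau_j$ be independent and uniform in $[0,1]$. Define
$$Z_j=\mathbf 1[\tau_j<\varphi_-(x,y_j)]\,\langle x,y_j\rangle^2,\qquad F(y_1,\dots,y_k)=\mathbb P_{x,\tau}\Big(\sum_jZ_j>\eta^2\Big).$$
If some $x_i$ has $\sum_j\langle x_i,y_j\rangle^2>\eta^2$, then $\|\Gamma-I\|>\eta$. So, given the $y_j$, the test fails with probability at least $1-(1-F)^k\ge F$.

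By (8), at least $1/16$ of the columns $x$ have $\mathbb E[Z_j\mid x]\ge\Delta/16$. For each of them, apply Lemma 15 with $a=\theta^2$, $b=\eta^2$ and $R=C\varepsilon^2m/d$. Here $b/a=(48\lambda)^2$, which is at most $k/3$ for small $c_0$. Using $\lambda>1/48$ to absorb constants, we get
$$\mathbb EF\ge(\varepsilon^2m/d)^{-C\lambda^2}\ge e^{-q/20}.$$
This is a contradiction if $\delta\le1/d$.

Now let $\delta>1/d$, so that $\lambda^2=O(\log d)$. Changing one $y_j$ changes $F$ by at most
$$\max_y\mathbb E_x\varphi_-(x,y)\le\Delta/\theta^2\le\lambda^2/d.$$
The Efron–Stein inequality gives $\operatorname{Var}F\le\lambda^4/d$. By Chebyshev's inequality, $F\ge d^{-1/10}/2$ with probability $1-o(1)$. The test then fails with probability $1-o(1)$, again a contradiction.

*Heavy rows.* Suppose the second inequality in (10) fails. Let $\xi_r(x)$ be the square of the $r$th entry of $x$ if $x$ is proper and this square is at least $1/(8s)$. Otherwise let $\xi_r(x)=0$. Put $w_r=\mathbb E\xi_r(x)$. Then $\xi_r\le9/4$ and $\sum_rw_r\ge1/16$.

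Every $w_r$ is at most $100/k$. Otherwise $\sum_i\xi_r(x_i)$ has mean $\mu>100$ and variance at most $9\mu/4$. It would exceed $50$ with probability at least $0.9$, and the test would fail. Therefore at least $k/3200$ rows are *rich*, meaning that $w_r\ge1/(32m)$.

Call row $r$ *bad* if the sublist of those $x_i$ with a non-zero $r$th entry does not pass. Fix a rich row $r$. Apply Lemma 15 with
$$a=\frac1{8s},\qquad b=3\eta,\qquad Z=\min(\xi_r,b)\ge\varepsilon\xi_r,\qquad R=\frac{288m}k.$$
Here $b/a=72\lambda\in[1,k/3]$. With probability at least $R^{-C\lambda}$, at least $L$ of the $x_i$ have $Z\ge\alpha$.

Condition on the set of such indices and take the first $L$. Change signs so that the $r$th entries of these columns are positive. This gives independent, identically distributed vectors $x_1',\dots,x_L'$, whose $r$th entries are at least $\sqrt\alpha$. The quantity $V=\|\sum_ix_i'\|^2/L$ is at most $9L/4$, and
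$$\mathbb EV=\mathbb E\|x_1'\|^2+(L-1)\|\mathbb Ex_1'\|^2\ge1-\eta+(L-1)\alpha\ge1+2\eta.$$
So $V>1+\eta$ with conditional probability at least $\varepsilon/L$, and in that event the row is bad. Since $L\le216\lambda$, $\varepsilon\ge\sqrt{d/m}$ and $\lambda>1/48$,
$$\mathbb P(r\text{ is bad})\ge(m/d)^{-C\lambda}\ge e^{-q/20}.$$
This is a contradiction if $\delta\le1/d$.

If $\delta>1/d$, the number of bad rows has mean at least $cd^{9/10}$. Changing one $x_i$ changes this number by at most $2s$, and
$$s=\lambda/\varepsilon\le(m/d)^{C\lambda}\le d^{1/10}.$$
By Efron–Stein, the variance is $O(d^{6/5})$. So some row is bad with probability $1-o(1)$, a contradiction. This proves (10). ∎

Combining the three theorems gives the trade-off (1).

**Corollary 17.** Fix $a\ge1$. The following holds with constants $C,c$ depending only on $a$. Let $d\ge C$, $\varepsilon\le1/2$, $d^{-a}\le\delta\le1/3$, $m\ge Cd/\varepsilon^2$ and $n\ge5d^2/(\varepsilon^4\delta)$. Put
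$$s_0=\frac1\varepsilon\left(\frac{\log d}{\log(m/d)}+\sqrt{\frac{\log d}{\log(\varepsilon^2m/d)}}\right),\qquad m_0=\frac{d^2}{\varepsilon^2\delta\log(2s)}.$$
A $(d,\varepsilon,\delta)$-OSE with $m$ rows and sparsity $s$ exists if $s\ge Cs_0$ or $m\ge Cm_0$. None exists if $s<cs_0$ and $m<cm_0$.

**Proof.** Here $q=\Theta(\log d)$ and $q\le\sqrt d$. Thus $\log(\varepsilon^2m/q)$ is at least both $\log(\varepsilon^2m/d)$ and $\frac12\log d$, and hence at least their geometric mean. So the third term of (3) is at most a constant times the second. Apply Theorems 6, 9 and 16. ∎

**Remark 18.** The bounds also match, with $q$ in place of $\log d$, when $\varepsilon\ge d^{-O(1)}$ and $q\le d^{0.99}$. In that range the first term of (3) dominates the third. We do not determine whether the third term is necessary for all remaining values of $\delta$. For $d=1$, that question is the $\log(1/\varepsilon)$ gap between the sparse Johnson–Lindenstrauss bounds of [KN14] and [NN13b].

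## 4 Applications

Theorem 9 can be substituted into any algorithm that uses only the OSE property. We record one example, for least squares regression under arbitrary constraints.

**Theorem 19.** Let $n>d\ge2$ and $\varepsilon\le1/2$. There is a random matrix $\Pi$ with $O(d/\varepsilon^2)$ rows and sparsity
$$O\Big(\frac1\varepsilon\Big(\frac{\log d}{\log(1/\varepsilon)}+\sqrt{\log d}\Big)\Big),$$
specified by $O(\log d\cdot\log(n/\varepsilon))$ random bits, with the following property. For any $A\in\mathbb R^{n\times d}$ and $y\in\mathbb R^n$, with probability at least $2/3$, for every $\mathcal C\subseteq\mathbb R^d$, any minimizer $\tilde x$ of $\|\Pi Ax-\Pi y\|$ over $\mathcal C$ satisfies
$$\|A\tilde x-y\|\le(1+4\varepsilon)\inf_{x\in\mathcal C}\|Ax-y\|.$$

**Proof.** Use the block construction, with block size rounded up to a power of two. Generate positions and signs by independent random polynomials of degree $O(\log d)$ over a binary field of size $\operatorname{poly}(n/\varepsilon)$. Apply Theorem 9 with $\delta=1/3$ to a $(d+1)$-dimensional space containing $y$ and the columns of $A$. The third term of (3) is $O(1)$. All residual norms are preserved up to $1\pm\varepsilon$, and $(1+\varepsilon)/(1-\varepsilon)\le1+4\varepsilon$. ∎
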